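\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setenumerate{label=(\roman*)}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title{A Bernoulli measure of maximal entropy\\ with no finitary coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steif asked whether the measure of maximal entropy of a $\Z^d$ shift of finite type, when it is unique and Bernoulli, has to be a finitary factor of an i.i.d.\ process. We show that the answer is negative for every $d\ge2$. The obstruction, which resembles a lemma of Gabor, comes from repeating an event in independent coding windows along a lattice, and the example is a self-simulating shift of finite type whose geometry is driven by its own random symbols. The same obstruction shows that Gaussian concentration does not imply the existence of a finitary coding, answering a question of Chazottes, Gallo and Takahashi. The construction also yields a shift of finite type that carries finitary factors of i.i.d.\ processes, but only with all moments of the coding radius infinite, answering a question of Holroyd, Schramm and Wilson.
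\end{abstract}

\section{Introduction}

A mixing shift of finite type (SFT) on $\Z$ has a unique measure of maximal entropy, and by a theorem of Keane and Smorodinsky \cite{KS} this measure is finitarily isomorphic to an i.i.d.\ process. It is natural to ask how much of this survives on $\Z^d$. To fix terms, let $X\sim(A^{\Z^d},p^{\Z^d})$ be an i.i.d.\ process, where $(A,p)$ is any standard probability space, and let $\phi$ be a measurable equivariant map into $\Sigma^{\Z^d}$, with $\Sigma$ finite. Distances are taken in the supremum norm, and $B(u,n)=u+[-n,n]^d$. The coding radius of $\phi$ is
\[
R_\phi(x)=\inf\{n:\ \phi(x')_0=\phi(x)_0\text{ for a.e. }x'\text{ that agrees with }x\text{ on }B(0,n)\},
\]
and $\phi(X)$ is a \emph{finitary factor} of $X$ if $R_\phi<\infty$ a.s. A process is \emph{Bernoulli} if it is isomorphic to an i.i.d.\ process.

The standard way of showing that a Bernoulli process has no finitary coding is due to Marton and Shields \cite{MS}; see also \cite{Steif}. A finitary factor of an i.i.d.\ process obeys the ergodic theorem at an exponential rate. More strongly, it has the \emph{blowing-up property}: for every $\varepsilon>0$ there is $\delta>0$ such that, for all large cubes $\Lambda$, if a set of patterns on $\Lambda$ has measure at least $e^{-\delta|\Lambda|}$, then its Hamming neighborhood of radius $\varepsilon|\Lambda|$ has measure at least $1-\varepsilon$. Along these lines van den Berg and Steif \cite{vdBS} showed that a phase transition prevents a Markov random field from having a finitary coding. In many uniqueness regimes, on the other hand, codings have been constructed \cite{vdBS,Spinka}. Steif then raised the following question, recorded as Question 18.2 in Boyle's list of open problems \cite{Boyle}:
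\begin{quote}
If a $\Z^d$-SFT, $d\ge2$, has a unique measure of maximal entropy, and this measure is Bernoulli, must it be a finitary factor of an i.i.d.\ process?
\end{quote}
Ray and Spinka \cite{RS} returned to the question after showing that proper $3$-colorings of $\Z^2$ satisfy its hypotheses. The closest negative result known to us is that of Berlow, Bernshteyn, Lyons and Weilacher \cite{BBLW}. They found SFTs that carry factors of i.i.d.\ processes but no finitary ones. Their theorem concerns the existence of some such factor, and does not address the measure of maximal entropy.

A counterexample faces two difficulties. First, uniqueness of the measure of maximal entropy tends to produce exactly the large deviation bounds that make the Marton--Shields criterion inapplicable. Second, the usual hierarchical methods for forcing large-scale behavior in an SFT impose a periodic grid, and then no invariant measure is even weakly mixing.

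For the first difficulty we use periodic repetition, as in a lemma of Gabor \cite{Gabor}. He models a finitary map on a finite torus, and then unrolls the torus over $\Z^d$ to bound from below the probabilities of periodic patterns in the image. We repeat one event in independent coding windows along a lattice that meets every row. The outcome, in Section \ref{sec:model}, is that a finitary factor can break all long horizontal runs of a symbol at a merely exponential cost. For the second difficulty we adapt the self-simulating tilings of Durand, Romashchenko and Shen \cite{DRS}, which build on work of G\'acs \cite{Gacs}, so that each level of the hierarchy lives on an irregular net of points. These nets can then be selected by random symbols written in the configuration itself.

\begin{thm}\label{thm:main}
For every $d\ge2$ there is a $\Z^d$-SFT with a unique measure of maximal entropy $\mu$, such that:
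\begin{enumerate}
\item a one-block code maps $\mu$ isomorphically onto a uniform i.i.d.\ process;
\item $\mu$ has the blowing-up property;
\item neither $\mu$ nor any other invariant measure on this SFT is a finitary factor of an i.i.d.\ process.
\end{enumerate}
\end{thm}

We claim no topological mixing property for this SFT, and the particular case of $3$-colorings is not decided here.

The obstruction also applies to a quantitative strengthening of the blowing-up property. For a function $f$ of finitely many coordinates, let $\delta_v(f)$ be the largest change in $f$ caused by changing the coordinate $v$. A process $Y$ has \emph{Gaussian concentration} with constant $C$ if, for all such $f$,
\[
\log\EE\, e^{f(Y)-\EE f(Y)}\le C\sum_v\delta_v(f)^2 .
\]
For independent variables this holds with $C=\frac18$, by McDiarmid's inequality \cite{McD}. Chazottes, Gallo and Takahashi \cite{CGT} proved it for finitary factors of i.i.d.\ processes whose coding volume has a finite second moment. They asked whether, conversely, it implies the existence of a finitary coding with suitable moments. In fact there need not be any finitary coding. In particular, the converse of the Marton--Shields theorem fails already for $d=1$.

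\begin{thm}\label{thm:gauss}
For every $d\ge1$ there is a $\{0,1\}$-valued $\Z^d$-process of full support that has Gaussian concentration and is a factor of an i.i.d.\ process, but is not a finitary factor of any i.i.d.\ process.
\end{thm}

Finally, Holroyd, Schramm and Wilson \cite{HSW} asked whether an SFT that carries a finitary factor of an i.i.d.\ process can force all moments of the coding radius to be infinite. Greb\'{\i}k and Rozho\v{n} \cite{GR} answered three other questions from that paper, and found SFTs with critical moments $1,\dots,d-1$. As a by-product of our construction, we can force far slower decay.

\begin{thm}\label{thm:slow}
For every $d\ge2$ there is a $\Z^d$-SFT that carries a finitary factor of an i.i.d.\ process, but such that for no such factor map $\phi$ is $\PP[R_\phi>r]$ bounded by a computable sequence of rationals tending to zero. In particular, $\EE[R_\phi^\alpha]=\infty$ for all such $\phi$ and all $\alpha>0$.
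\end{thm}

\section{The helical torus model}\label{sec:model}

Let $Y=\phi(X)$ be a finitary factor of an i.i.d.\ process, and fix $n\ge1$. As in \cite{Gabor}, put $\phi^n(x)_v=\phi(x)_v$ if the coding radius at $v$ is at most $n$, and $\phi^n(x)_v=*$ otherwise. There is a measurable function $g$ such that, almost surely,
\[
\phi^n(x)_v=g\big((x_{v+w})_{w\in B(0,n)}\big).
\]
This local map can be run on any torus into which $B(0,n)$ embeds. Put $M=2n+1$ and $N=M^d$, and let
\[
\Gamma_n=\{v\in\Z^d:\ v_1+Mv_2+\dots+M^{d-1}v_d\equiv0 \pmod N\},\qquad \T_n=\Z^d/\Gamma_n .
\]

\begin{defn}
The \emph{helical model} of $\phi$ consists of $\hat X\sim(A^{\T_n},p^{\T_n})$ and its image $\hat Y=\hat\phi^n(\hat X)$, where $\hat\phi^n(\hat x)_u=g\big((\hat x_{u+w})_{w\in B(0,n)}\big)$ for $u\in\T_n$.
\end{defn}

A \emph{run of length $\ell$} is a set of the form $\{v,v+e_1,\dots,v+(\ell-1)e_1\}$. Since $e_1$ generates the cyclic group $\T_n$, of order $N$,
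\begin{equation}\label{eq:run}
\text{every run of length $N$ meets $\Gamma_n$.}
\end{equation}
Moreover, each residue modulo $N$ has a unique base $M$ expansion with $d$ digits in $[-n,n]$. Hence $B(0,n)$ is a fundamental domain for $\Gamma_n$, and for $b\in\Sigma$,
\begin{equation}\label{eq:marginal}
\PP[\hat Y_0=b]=\PP[Y_0=b,\ R_\phi\le n].
\end{equation}

The following is analogous to the unrolling step from the proof of \cite[Lemma 2.3]{Gabor}. There, one torus configuration is repeated in all fundamental domains. We only ask the copies to lie in a common event, which allows $p$ to be non-atomic.

\begin{lem}\label{lem:unroll}
For every $b\in\Sigma$ and every finite $F\subset\Gamma_n$,
\[
\PP[Y_v=b\text{ for all }v\in F]\ge\PP[\hat Y_0=b]^{|F|}.
\]
\end{lem}

\begin{proof}
For $v\in\Gamma_n$, project the restriction of $X$ to $B(v,n)$ to a configuration $\hat X^v$ on $\T_n$. These cubes are disjoint fundamental domains, so the $\hat X^v$ are independent copies of $\hat X$. Also $\hat\phi^n(\hat X^v)_0=\phi^n(X)_v$, and when this symbol is $b$, so is $Y_v$.
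\end{proof}

\begin{cor}\label{cor:obs}
Let $Y$ be a $\{0,1\}$-valued finitary factor of an i.i.d.\ process, with $\PP[Y_0=0]>0$. Then there are $N$ and $\theta>0$ such that, for all $r$,
\[
\PP[B(0,r)\text{ contains no run of length $N$ on which }Y=1]\ge\theta^{|B(0,r)|}.
\]
\end{cor}

\begin{proof}
By (\ref{eq:marginal}), $\theta=\PP[\hat Y_0=0]$ is positive for some $n$. Apply Lemma \ref{lem:unroll} with $F=\Gamma_n\cap B(0,r)$, and use (\ref{eq:run}).
\end{proof}

Repeating a pattern along a lattice is also a known device in Borel and Baire-measurable combinatorics \cite{GJKS}; see \cite{BBLW} for the connection of that subject with finitary factors.

\section{Self-simulation on nets}\label{sec:sim}

This section shows that a hierarchy of local constraints on $\Z^2$ can be enforced by an SFT without changing its invariant measures. The use of the recursion theorem with a growing zoom factor is taken from \cite{DRS}. What we need in addition is that no grid is imposed, and that the auxiliary symbols are almost surely determined by the hierarchy.

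Given an integer $K$, put
\[
n_k=K+k,\qquad L_0=1,\qquad L_{k+1}=2^{n_k}L_k .
\]
Then $\log_2L_{k+1}\le n_k^2$ and $L_0+\dots+L_k\le2L_k$. A set $V\subset\Z^2$ is \emph{$L$-separated} if its points are at mutual distances at least $L$. It is an \emph{$L$-net} if, in addition, every site is within distance $2L$ of $V$. A square of $L\times L$ sites contains at most one point of an $L$-net, so a stationary random $L$-net satisfies
\begin{equation}\label{eq:density}
\PP[0\in V]\le L^{-2}.
\end{equation}

\begin{defn}
A \emph{rule} is a polynomial-time algorithm $\mathcal R$ that accepts or rejects its input. A \emph{hierarchy} for $(\mathcal R,K)$ is a sequence $(V_k,a_k)_{k\ge0}$, where $V_0=\Z^2$, each $V_k$ is an $L_k$-net, and $a_k:V_k\to\{0,1\}^{n_k^3}$ assigns \emph{labels}, such that $\mathcal R$ holds at every $u\in V_k$, for every $k$. By this we mean that $\mathcal R$ accepts the input consisting of $K$ and $k$ in unary, and of the two lists
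\[
\{(v-u,a_j(v)):\ v\in V_j\cap B(u,20L_j)\},\qquad j=k,\,k+1,
\]
with coordinates in binary.
\end{defn}

The set $\HH$ of hierarchies is a closed invariant subset of a countable product of full shifts.

\begin{prop}\label{prop:sim}
For every rule $\mathcal R$ and every large enough $K$ there are a $\Z^2$-SFT $\Omega$, an equivariant map $\Psi:\Omega\to\HH$, and an invariant Borel set $\HH_0\subset\HH$, such that:
\begin{enumerate}
\item level $k$ of $\Psi(\omega)$ at a site $z$ is determined by $\omega$ on $B(z,2L_k)$, and $a_0(z)$ is determined by $\omega_z$;
\item $\HH_0$ has full measure for every invariant probability measure on $\HH$;
\item every point of $\HH_0$ has exactly one preimage under $\Psi$.
\end{enumerate}
\end{prop}

\begin{proof}
When working at level $k$ we abbreviate
\[
n=n_k,\qquad L=L_k,\qquad Q=2^n,\qquad L'=QL,\qquad T=2^{\lfloor n/2\rfloor}.
\]

\emph{Step 1: marks and nodes.}
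A \emph{$k$-configuration} is an $L$-net $V$ with \emph{marks} $m:V\to\{0,1\}^{n^4}$. The \emph{view} of $u\in V$ is the word formed by $K$ and $k$ in unary, followed by the pairs $(v-u,m(v))$, $v\in V\cap B(u,20L)$, in lexicographic order of $v$. Its length is $O(n^4)$. Once the displacements $v-u$ are known, each letter of the view is either known, or is a specified bit of the mark of a specified point.

For a site $c$ and integers $|i|,|j|\le5Q$, define the \emph{node}
\begin{equation}\label{eq:node}
c[i,j]=\text{the lexicographically first point of }V\cap B\big(c+5L(i,j),\,2L\big).
\end{equation}
The nodes of $c$ are distinct and lie in $B(c,26L')$. Nodes whose indices differ by at most one in each coordinate are within $9L$ of each other. Given $c-u$, the view of $u$ identifies all nodes of $c$ in $B(u,10L)$, along with their indices. We use three families of nodes:
\begin{itemize}
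\item \emph{row $t$ of $c$} consists of the nodes $c[\,\cdot\,,t]$, for $0\le t<(n+1)^4$;
\item \emph{column $i$ of $c$} consists of the nodes $c[i,\,\cdot\,]$, for $0\le i<T$;
\item the \emph{tableau of $c$} consists of the nodes $c[i,j]$ with $0\le i,j<T$.
\end{itemize}

Let $\mathsf M$ be a deterministic Turing machine with a single one-sided tape, to be chosen in Step 3. The first $n^3$ bits of $m(u)$ are a label $a(u)$. The remaining bits encode the following data, with exactly one valid encoding for each value:
\begin{itemize}
\item a \emph{chart} $C(u)$, which is an $L'$-separated subset of $B(u,50L')$, recorded relative to $u$, with a label of $(n+1)^3$ bits at each of its points;
\item for each $c\in C(u)$, three \emph{registers}, each possibly empty: a row register for one bit, a column register for one input letter or blank, and a tape register for one tape symbol of $\mathsf M$ together with the state of the head, if present.
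\end{itemize}
A chart has at most $101^2$ points, so these data take $O(n^3)$ bits, with a constant depending on $\mathsf M$.

The intention is that the charts describe the next net, the rows of $c$ carry its mark, the columns of $c$ collect its view, and the tableau runs $\mathsf M$ on that view.

\medskip
\emph{Step 2: the tests.}
The following tests are made at $u$, for all $c\in C(u)$.
\begin{enumerate}[label=(T\arabic*)]
\item All marks in the view are valid encodings. The row, column and tape registers of $u$ for $c$ are nonempty exactly when $u$ lies in a row, a column, and the tableau of $c$, respectively.
\item For each $v$ in the view, the labeled sets $C(u)$ and $C(v)$ agree on $B(u,50L')\cap B(v,50L')$. Every site of $B(u,2L)$ is within $2L'$ of $C(u)$. The rule $\mathcal R$ holds at $u$, with $C(u)$ in the role of level $k+1$.
\item If $u$ lies in a row or a column of $c$, the corresponding register agrees with those of the adjacent nodes of that row or column. In row $t<(n+1)^3$, the register holds bit $t$ of the label of $c$.
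\item Suppose $u$ lies in column $i$ of $c$. The set $C(u)\cap B(c,20L')$ fixes the format of the level $k+1$ view of $c$, which we pad with blanks. If it determines letter $i$ of this view, the column register holds that letter. If letter $i$ is to be bit $t$ of the mark of $c'$, the column register agrees with the row register for $c'$ of every node of row $t$ of $c'$ in $B(u,10L)$.
\item Suppose $u=c[i,j]$ lies in the tableau. If $j=0$, its tape symbol is the content of its column register, and the head is present, in the initial state, exactly when $i=0$. If $j>0$, its tape register results from those of $c[i-1,j-1]$, $c[i,j-1]$ and $c[i+1,j-1]$ by one step of $\mathsf M$. Cells outside the tableau count as blank, and a halted machine stays unchanged.
\item If $u=c[i,T-1]$ lies in the tableau and carries the head, then the state is accepting.
\end{enumerate}

\emph{Step 3: the choice of $\mathsf M$ and $K$.}
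The tests use only the view $w$ of $u$ and a description $e$ of $\mathsf M$. They involve one call to $\mathcal R$, single steps of $\mathsf M$, and calculations with a bounded number of points and squares whose coordinates have $O(n^2)$ bits. So they are performed by one algorithm $\mathsf G(e,w)$, independent of $K$ and $k$, which runs in time polynomial in $|e|+|w|$ on all inputs.

By Kleene's recursion theorem there is a machine $\mathsf M$, with description $e$, that computes $w\mapsto\mathsf G(e,w)$. The machine given by the usual proof first writes down $e$ and then runs $\mathsf G$, so it runs in polynomial time. We fix this $\mathsf M$, and only then choose $K$. Since $T$ is exponential in $n$, the following hold for all $k$ when $K$ is large:
\begin{itemize}
\item the data of Step 1 fit into a mark;
\item every level $k+1$ view has length less than $T$, and $\mathsf M$ halts on it in fewer than $T-1$ steps;
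\item $100T\le Q$.
\end{itemize}

Call a $k$-configuration \emph{legal at $u$} if $\mathsf M$ accepts the view of $u$, that is, if (T1)--(T6) hold at $u$. Let $\Omega$ be the set of $m$ for which the $0$-configuration $(\Z^2,m)$ is legal everywhere. This is an SFT.

\medskip
\emph{Step 4: decoding.}
Let $(V,m)$ be a $k$-configuration that is legal everywhere. For any site $c$, the set $V\cap B(c,50L')$ is connected by steps of length at most $5L$. Indeed, any two of its points are within $2L$ of sites of $B(c,50L'-2L)$. Join these sites by a lattice path in the smaller square, and replace each site of the path by a point of $V$ within $2L$ of it. It now follows from (T2) that all charts are restrictions of a single labeled set $V'$, and that $V'$ is an $L'$-net.

By (T3), row $t$ of $c\in V'$ carries a single bit. These bits form a mark $m'(c)$, which begins with the label of $c$.

We claim that column $i$ of $c$ carries letter $i$ of the view of $c$ in $(V',m')$. The only case to check is that of bit $t$ of $m'(c')$, where $|c'-c|\le20L'$. The site $z=(c_1+5Li,\ c'_2+5Lt)$ is within $21L'$ of both $c$ and $c'$. Therefore column $i$ of $c$ and row $t$ of $c'$ each have a node within $5L$ of $z$. Test (T4) applies to these two nodes, and (T3) gives the claim.

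By (T5), the tableau of $c$ is then the computation of $\mathsf M$ on the view of $c$, and by (T6) it accepts. So $(V',m')$ is legal everywhere. Starting from $\omega\in\Omega$ and iterating, we obtain legal configurations $(V_k,m_k)$ for all $k$. Their labels form a hierarchy $\Psi(\omega)$, by (T2). Level $k+1$ at $z$ is read from level $k$ on $B(z,L_{k+1})$, which proves (i).

\medskip
\emph{Step 5: encoding.}
Fix $\eta=(V_k,a_k)_k\in\HH$. Let $m'$ be any marks on $V_{k+1}$, legal or not, that begin with the labels $a_{k+1}$. Define marks $\Enc_k(m')$ on $V_k$ as follows. The labels and charts are those of $\eta$. The rows carry $m'$, the columns carry the views in $(V_{k+1},m')$, the tableaux carry the computations on these views, and all other registers are empty. Every point with a nonempty register lies in
\[
\mathcal A_k=\bigcup_{c\in V_{k+1}}\big\{z\in B(c,26L'):\ \min(|z_1-c_1|,|z_2-c_2|)\le5TL\big\}.
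\]
The construction and Step 4 give three facts.
\begin{enumerate}[label=(\alph*)]
\item $\Enc_k(m')$ passes (T1)--(T5) everywhere. It passes (T6) at $u$ if $u\notin\mathcal A_k$, and also if $m'$ is legal throughout $B(u,L')$.
\item $\Enc_k(m')(u)$ depends on $m'$ only through its restriction to $B(u,50L')$. If $u\notin\mathcal A_k$, it does not depend on $m'$ at all.
\item If $\Psi(\omega)=\eta$, then the marks decoded from $\omega$ satisfy $m_k=\Enc_k(m_{k+1})$ for all $k$.
\end{enumerate}

Let $\HH_0$ be the invariant set of hierarchies for which $\dist(0,\mathcal A_k)/L_k\to\infty$. For any invariant measure, (\ref{eq:density}) gives
\[
\PP[\dist(0,\mathcal A_k)\le TL]=O\big(TL\cdot L'/(L')^2\big)=O(2^{-n_k/2}).
\]
The Borel--Cantelli lemma proves (ii).

Now let $\eta\in\HH_0$. For each $J$, choose any marks $m^J_{J+1}$ beginning with the labels $a_{J+1}$, and put $m_k^J=\Enc_k(m^J_{k+1})$ for $k\le J$. If $J$ is large, $B(0,200L_J)$ misses $\mathcal A_J$. By (a), $m_J^J$ is legal on this square, and descending through the levels, each $m_k^J$ with $k\le J$ is legal on $B(0,100L_J)$. By (b), for $J'\ge J$ the marks $m_J^{J'}$ and $m_J^J$ agree on $B(0,200L_J)$. Since $50(L_1+\dots+L_J)\le100L_J$, it follows that $m_k^{J'}$ and $m_k^J$ agree on $B(0,100L_J)$ for all $k\le J$.

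Thus the limits $m_k=\lim_Jm_k^J$ exist, are legal everywhere, and satisfy $m_k=\Enc_k(m_{k+1})$. Hence $m_0\in\Omega$ and $\Psi(m_0)=\eta$. By (c), the same use of (b) shows that any preimage of $\eta$ agrees with $m_0^J$ on $B(0,100L_J)$ for all large $J$. This proves (iii).
\end{proof}

\begin{cor}\label{cor:sim}
The map $\Psi^{-1}:\HH_0\to\Omega$ is continuous. Moreover, $\Psi$ induces a bijection between the invariant measures on $\Omega$ and on $\HH$, and it is an isomorphism between corresponding measures.
\end{cor}

\begin{proof}
The space $\Omega$ is compact and $\Psi$ is continuous. If $\eta_i\to\eta$ in $\HH_0$, then every limit point of $\Psi^{-1}(\eta_i)$ is a preimage of $\eta$, so it equals $\Psi^{-1}(\eta)$. The rest follows from Proposition \ref{prop:sim}(ii) and (iii).
\end{proof}

\section{The measure of maximal entropy}\label{sec:mme}

We now describe the hierarchy used for Theorem \ref{thm:main}. Each net is a random greedy thinning of the preceding one. The points of level $k$ paint runs of length about $L_k/4$, unless a run of a higher level is nearby.

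For $k\ge1$ put $\lambda_k=L_k/4$ and $I_k(u)=\{u,u+e_1,\dots,u+\lambda_ke_1\}$. Call $W\subset\Z^2$ a \emph{$\lambda$-system} if each of its points lies on a run of length $\lambda+1$ inside $W$, and any two of its points at distance at most $\lambda$ lie on a common run inside $W$. A $\lambda_k$-system meets $B(u,2L_k)$ in at most $16^2$ runs.

The label of $u\in V_k$ encodes a \emph{priority} $\rho_k(u)\in\{0,1\}^{3n_k}$ and a \emph{coin} $s_k(u)\in\{0,1\}$. For $k\ge1$ it also encodes a word $q_k(u)\in\{0,1\}^{3n_{k-1}}$ and a union $P_k(u)\subset B(u,2L_k)$ of at most $16^2$ runs, recorded relative to $u$. This takes $O(n_k^2)$ bits, and we allow exactly one encoding of each value. For $u,v\in V_k$, write $v\succ u$ if $\rho_k(v)>\rho_k(u)$ as binary numbers, or if the priorities are equal and $v$ is lexicographically later than $u$. The conditions on a hierarchy are the following.
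\begin{enumerate}[label=(H\arabic*)]
\item $V_{k+1}\subset V_k$, and $q_{k+1}=\rho_k$ on $V_{k+1}$. A point $u\in V_k$ belongs to $V_{k+1}$ if and only if there is no $v\in V_{k+1}$ with $|v-u|<L_{k+1}$ and $v\succ u$ in the order of $V_k$.
\item For $c\in V_{k+1}$, the word $\rho_{k+1}(c)s_{k+1}(c)$ is the sequence of coins $s_k(c[i,0])$, $0\le i\le3n_{k+1}$, where the nodes are defined from $V_k$ by (\ref{eq:node}).
\item For $k\ge1$ there are $\lambda_k$-systems $W_k$ such that $P_k(u)=W_k\cap B(u,2L_k)$ for all $u\in V_k$, and
\begin{equation}\label{eq:paint}
W_k=W_{k+1}\cup\bigcup\big\{I_k(u):\ u\in V_k,\ \dist(I_k(u),W_{k+1})>\lambda_k\big\}.
\end{equation}
\end{enumerate}

These conditions are expressed by a rule. In (H1), the point $u$ checks the inclusion inside $B(u,2L_k)$, checks $q_{k+1}(u)=\rho_k(u)$ if $u\in V_{k+1}$, and reads the priorities of its competitors from $q_{k+1}$. Condition (H2) is checked at the nodes. For (H3), $u$ checks that the sets $P_k(v)$ it sees agree on overlaps. It then knows $W_k$ and $W_{k+1}$ on $B(u,18L_k)$. The remaining requirements have range at most $L_k$, and $u$ checks them at the sites of $B(u,2L_k)$. This concerns a bounded number of rectangles with $O(n_k^2)$-bit corners, so it takes polynomial time.

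Fix a large $K$, and let $\HH,\Omega,\Psi$ be as in Proposition \ref{prop:sim}. The \emph{noise} of a hierarchy is $(\rho_0(u),s_0(u))_{u\in\Z^2}\in\Xi^{\Z^2}$, where $\Xi=\{0,1\}^{3K+1}$. Write $\beta$ for the uniform product measure on $\Xi^{\Z^2}$, and $\pi:\Omega\to\Xi^{\Z^2}$ for the one-block code that reads the noise.

\begin{prop}\label{prop:greedy}
For $\beta$-a.e.\ noise, (H1) and (H2) have a unique solution $(V_k,\rho_k,s_k)_k$, and it extends to a hierarchy.
\end{prop}

\begin{proof}
Suppose inductively that levels $0,\dots,k$ are a.s.\ determined, that $V_k$ is an $L_k$-net, and that given $V_k$ the pairs $(\rho_k(u),s_k(u))$ are independent and uniform. Put $Q=2^{n_k}$, and join points of $V_k$ at distance less than $L_{k+1}$. This graph has degrees at most $4Q^2$, while there are $D=Q^3\ge8Q^2$ priorities. There are at most $(t+1)^D$ nondecreasing sequences of $t$ priorities. So the probability that a given point starts a $\succ$-increasing path with $t$ vertices is at most
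\[
(4Q^2)^t(t+1)^DD^{-t}\longrightarrow0 .
\]
Hence a.s.\ there is no infinite increasing path, and (H1) is a well-founded recursion. Its unique solution $V_{k+1}$ is a function of $(V_k,\rho_k)$. It is a maximal $L_{k+1}$-separated subset of $V_k$, and hence an $L_{k+1}$-net.

The nodes in (H2) are at distance less than $L_{k+1}/2$ from $c$, so no node is used twice. The coins $s_k$ are independent and uniform given $(V_k,\rho_k)$. The induction hypothesis therefore holds at level $k+1$.

To obtain the sets $W_k$, put $W_J^J=\emptyset$ and define $W_k^J$ for $1\le k<J$ by (\ref{eq:paint}). Distinct runs $I_k(u)$ are at distance at least $L_k-\lambda_k>\lambda_k$, so each $W_k^J$ is a $\lambda_k$-system. Any pointwise subsequential limit as $J\to\infty$ satisfies (H3).
\end{proof}

We keep the notation $W_k^J$, noting that these sets depend only on the nets.

\begin{prop}\label{prop:inv}
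For every invariant measure on $\HH$:
\begin{enumerate}
\item almost surely, $W_k=\lim_{J}W_k^J$ pointwise, for every $k\ge1$;
\item the entropy of the measure equals the entropy of its noise.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{eq:paint}), whether $z\in W_k$ is decided by $V_k$ and $W_{k+1}\cap B(z,2\lambda_k)$. Put $r=L_{J-1}$, so that $\sum_{j<J}2\lambda_j\le r\le\lambda_J$. Then $W_k$ and $W_k^J$ agree at $z$ unless $W_J$ meets $B(z,r)$. In that case $W_J$ contains at least $r$ sites of $B(z,2r)$. Points of $W_J$ in the same column are more than $\lambda_J$ apart, so $\PP[0\in W_J]\le1/\lambda_J$. By Markov's inequality,
\[
\PP[W_J\cap B(z,r)\ne\emptyset]\le\frac{(5r)^2}{r\lambda_J}=\frac{100L_{J-1}}{L_J}.
\]
This is summable in $J$, and (i) follows.

Let $Z^k$ be the finite-valued process that records $(V_j,\rho_j,s_j)_{j\le k}$, so that $Z^0$ is the noise. By (i), these processes together generate the $\sigma$-algebra, and the entropy of the measure is $\lim_kh(Z^k)$. Suppose we know $Z^k$ on $B(0,r)$, and $Z^{k+1}$ on the frame $B(0,r)\setminus B(0,r-L_{k+1})$. Going through the points of $V_k\cap B(0,r-L_{k+1})$ in decreasing order, we recover $V_{k+1}$ from (H1), and then its priorities and coins from (H2). The frame has $O_k(r)$ sites, so $h(Z^{k+1})=h(Z^k)$. This proves (ii).
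\end{proof}

\begin{prop}\label{prop:runs}
In every hierarchy, $W_1$ contains no two vertically adjacent sites, and for every $k\ge1$ it contains a run of length $\lambda_k$ inside $B(0,3L_k)$.
\end{prop}

\begin{proof}
The first claim holds in any $\lambda_1$-system. Take $u\in V_k\cap B(0,2L_k)$. By (\ref{eq:paint}), either $u\in W_k$, or $W_{k+1}$ comes within $\lambda_k$ of $I_k(u)$. In both cases $W_k$ meets $B(u,2\lambda_k)$, so it contains a run of length $\lambda_k$ inside $B(u,L_k)$. Finally, $W_k\subset W_1$.
\end{proof}

These propositions and Corollary \ref{cor:obs} give the main result.

\medskip
\noindent\textbf{Theorem \ref{thm:main}.} \textit{For every $d\ge2$ there is a $\Z^d$-SFT with a unique measure of maximal entropy $\mu$, such that: (i) a one-block code maps $\mu$ isomorphically onto a uniform i.i.d.\ process; (ii) $\mu$ has the blowing-up property; (iii) neither $\mu$ nor any other invariant measure on this SFT is a finitary factor of an i.i.d.\ process.}

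\begin{proof}
We start with $d=2$. By Proposition \ref{prop:greedy}, the noises of hierarchies form a compact set of full $\beta$-measure, which must be all of $\Xi^{\Z^2}$. Lifting $\beta$, averaging over large squares and passing to a limit gives an invariant measure on $\HH$ with noise $\beta$. By Corollary \ref{cor:sim}, there is an invariant measure $\mu$ on $\Omega$ with $\pi_*\mu=\beta$.

For every invariant measure $\nu$ on $\Omega$, Corollary \ref{cor:sim} and Proposition \ref{prop:inv}(ii) give
\begin{equation}\label{eq:entropy}
h(\nu)=h(\pi_*\nu)\le\log|\Xi|,
\end{equation}
with equality exactly when $\pi_*\nu=\beta$. In that case, Propositions \ref{prop:greedy} and \ref{prop:inv}(i) recover $\Psi(\omega)$, and hence $\omega$, from $\pi(\omega)$ almost surely. The recovering map $\Phi$ does not depend on $\nu$, so $\nu=\Phi_*\beta=\mu$. This proves uniqueness and (i).

For $d>2$, take the SFT of configurations whose restriction to each plane $\Z^2\times\{y\}$ lies in $\Omega$. Under an invariant measure $\nu$, all planes have the same $\Z^2$-invariant law. By (\ref{eq:entropy}), the conditional entropy of the pattern on $B(0,r)$ given its noise is at most $(2r+1)^{d-2}\cdot o(r^2)$. So (\ref{eq:entropy}) holds in dimension $d$ as well. If the noise is uniform, each plane is a.s.\ the image of its own noise under $\Phi$. Conversely, applying $\Phi$ to each plane of a uniform noise gives an invariant measure. Uniqueness and (i) follow.

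For (iii), let $Y$ be the indicator of the union of the sets $W_1$ of all planes. By Proposition \ref{prop:sim}(i), $Y$ is a sliding block code of $\omega$. If $\omega$ were a finitary factor of an i.i.d.\ process, the same would be true of $Y$. By Proposition \ref{prop:runs}, $\PP[Y_0=0]\ge\frac12$, so Corollary \ref{cor:obs} applies and provides some $N$. Choose $k$ with $\lambda_k\ge N$, and put $r=3L_k$. By Proposition \ref{prop:runs}, the event in Corollary \ref{cor:obs} is empty, a contradiction.

It remains to prove (ii). Fix $\varepsilon>0$, and put $h=\log|\Xi|$ and $\Lambda=B(0,r)$. By (i), there is a sliding block code $\psi$, of some radius $t$, with $\mu[\psi(\pi\omega)_0\ne\omega_0]<\varepsilon$. Call a pattern $w$ of the SFT on $\Lambda$ \emph{good} if $w$ and $\psi(\pi w)$ differ in at most $2\varepsilon|\Lambda|$ sites of $B(0,r-t)$, and \emph{bad} otherwise.

There is $\kappa>0$ such that, for large $r$, at most $e^{(h-\kappa)|\Lambda|}$ patterns are bad. Otherwise, the number of bad patterns would be at least $e^{(h-o(1))|\Lambda|}$ along a subsequence. Extend each of them to a point of the SFT, and average the uniform measure on these points over the translations in $\Lambda$. As in the proof of the variational principle \cite{Mis}, any weak limit is an invariant measure of entropy at least $h$. It gives the event $\psi(\pi\omega)_0\ne\omega_0$ probability at least $2\varepsilon$, which contradicts uniqueness. Each pattern determines its noise, and so has measure at most $e^{-h|\Lambda|}$. Thus the bad patterns have total measure at most $e^{-\kappa|\Lambda|}$.

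Now let $E$ be a set of patterns with $\mu(E)\ge e^{-\delta|\Lambda|}$, where $\delta<\kappa$. For large $r$, the noises of the good patterns in $E$ form a set $E'$ of measure at least $e^{-2\delta|\Lambda|}$. If $\delta$ is small enough, the blowing-up property of i.i.d.\ processes shows that, with probability at least $1-\varepsilon$, the noise on $\Lambda$ is within Hamming distance $\varepsilon|\Lambda|/(2t+1)^d$ of $E'$. If this happens and $\omega|_\Lambda$ is good, then its distance from $E$ is at most
\[
(2\varepsilon+\varepsilon+2\varepsilon)|\Lambda|+|\Lambda\setminus B(0,r-t)|\le6\varepsilon|\Lambda| .
\]
As $\varepsilon$ was arbitrary, (ii) follows.
\end{proof}

\section{Gaussian concentration}\label{sec:gauss}

The example for Theorem \ref{thm:gauss} has full support, so here we need the exponential bound in Corollary \ref{cor:obs}, and not only its positivity. We first construct one process for each run length.

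\begin{prop}\label{prop:layer}
For every $k\ge1$ and $\varepsilon>0$ there is a $\{0,1\}$-valued factor $Z$ of an i.i.d.\ $\Z$-process such that:
\begin{enumerate}
\item $\PP[Z_0=1]\le\varepsilon$, and $Z$ vanishes on any given finite interval with positive probability;
\item the probability $\alpha_r$ that $[-r,r]$ contains no $k$ consecutive ones satisfies $\alpha_r^{1/r}\to0$;
\item $Z$ has Gaussian concentration with constant $\varepsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be large. Take independent variables $U_i$, uniform on $[0,1]$, and $J_i$, uniform on $\{0,\dots,L-1\}$. Put
\[
S=\{s\in\Z:\ U_s>U_i\text{ whenever }0<|i-s|\le L\},
\]
and let $Z$ be the indicator of $\bigcup_{s\in S}[s+J_s,\,s+J_s+k)$. The points of $S$ are more than $L$ apart, so $\PP[Z_0=1]\le k/L$. If $U$ is increasing on a large enough neighborhood of an interval, then $Z$ vanishes on that interval. This gives (i).

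Cut $\Z$ into blocks $D_b=[bL,(b+1)L)$. If the maximum of $U$ on a block exceeds its maxima on both adjacent blocks, then the block meets $S$. So if $m$ consecutive blocks miss $S$, their maxima first decrease and then increase. This has probability $2^{m-1}/m!$. Any point of $S\cap[-r,r-L-k]$ produces $k$ consecutive ones in $[-r,r]$, and (ii) follows.

For (iii), fix $f$ and put $a_u=\sum_{i=u}^{u+k-1}\delta_i(f)$. Then $\sum_ua_u^2\le k^2\sum_i\delta_i(f)^2$. Adding the interval $[u,u+k)$ to the union defining $Z$, or omitting it, changes $f$ by at most $a_u$.

Condition on $U$, and reveal the finitely many relevant $J_s$, $s\in S$, one at a time. Comparing with the configuration in which the interval of $s$ is omitted, we can write the martingale increment as $g(J_s)-\EE g(J_s)$, where $|g(j)|\le a_{s+j}$. Put $\sigma^2=\sum_{j=0}^{L-1}a_{s+j}^2$. We claim that
\begin{equation}\label{eq:subg}
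\log\EE\,e^{g-\EE g}\le4\sigma^2/\log L .
\end{equation}
If $\sigma\ge\frac12\log L$, this follows from $g-\EE g\le2\sigma$. Otherwise,
\[
\log\EE\,e^{g}-\EE g\le\EE[e^g-1-g]\le\tfrac12e^{\sigma}\,\EE g^2\le\frac{\sigma^2}{2\sqrt L},
\]
which also gives (\ref{eq:subg}). The intervals $[s,s+L)$, $s\in S$, are disjoint. So, writing $F(U)=\EE[f(Z)\mid U]$,
\[
\log\EE\big[e^{f(Z)-F(U)}\,\big|\,U\big]\le\frac4{\log L}\sum_ua_u^2 .
\]

Changing $U$ on $D_b$ removes at most three points from $S$ and adds at most three, all in $D_{b-1}\cup D_b\cup D_{b+1}$. Each such point $s$ changes $F$ by at most $\frac1L\sum_{j=0}^{L-1}a_{s+j}$. The oscillation of $F$ in this block is therefore at most
\[
c_b=\frac6L\sum_{u\in D_{b-1}\cup\dots\cup D_{b+2}}a_u .
\]
By Cauchy--Schwarz, $\sum_bc_b^2\le\frac{576}L\sum_ua_u^2$. McDiarmid's inequality gives $\log\EE\,e^{F-\EE F}\le\frac{72}L\sum_ua_u^2$. Altogether, $Z$ has Gaussian concentration with constant $k^2(4/\log L+72/L)$, which is below $\varepsilon$ for large $L$.
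\end{proof}

Superimposing these processes gives the example.

\medskip
\noindent\textbf{Theorem \ref{thm:gauss}.} \textit{For every $d\ge1$ there is a $\{0,1\}$-valued $\Z^d$-process of full support that has Gaussian concentration and is a factor of an i.i.d.\ process, but is not a finitary factor of any i.i.d.\ process.}

\begin{proof}
Let $Z^k$ be given by Proposition \ref{prop:layer} with $\varepsilon=2^{-k}$, and let $\xi$ be a sequence of fair coins, all independent. For $d=1$, put $Y_i=\max(\xi_i,Z^1_i,Z^2_i,\dots)$. For $d>1$, place independent copies of this process on the lines parallel to $e_1$. In either case $Y$ is a factor of an i.i.d.\ process.

The probability that $Z^k$ vanishes on a finite interval $I$ is positive, and is at least $1-2^{-k}|I|$. So with positive probability all the $Z^k$ vanish on $I$. Hence $Y$ has full support.

Consider $f(\max(\xi,Z^1,\dots,Z^m))$ as a function of one of its $m+1$ arguments. Its oscillation at site $i$ is at most $\delta_i(f)$, and this stays true after averaging over some of the other arguments. Revealing the arguments in turn gives Gaussian concentration with constant $\frac18+\sum_k2^{-k}$. By bounded convergence the same holds for $Y$ when $d=1$. Revealing the lines in turn gives it for all $d$.

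Finally, for any $N$, the probability that $B(0,r)$ contains no run of $N$ ones is at most $\alpha_r^{(2r+1)^{d-1}}$, where $\alpha_r$ refers to $Z^N$. For every $\theta>0$, this is eventually smaller than $\theta^{|B(0,r)|}$. By Corollary \ref{cor:obs}, $Y$ is not a finitary factor of an i.i.d.\ process.
\end{proof}

\section{Infinite moments}\label{sec:slow}

Theorem \ref{thm:slow} follows from Proposition \ref{prop:sim} with a different rule, which passes the parity of a position down through many levels.

Let $t_j\in\mathbb N\cup\{\infty\}$ be the halting time of the $j$th Turing machine on the empty input, and put $\chi(z)=(-1)^{z_1}$. The \emph{parent} of $u\in V_k$ is the lexicographically first point of $V_{k+1}\cap B(u,2L_{k+1})$. The label of $u$ consists of numbers $\tau_{k,j}(u)\in\{-1,0,1\}$, for $0\le j\le k$. Writing $c$ for the parent of $u$, we require
\begin{equation}\label{eq:tau}
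\tau_{k,j}(u)=\begin{cases}1&\text{if }t_j\le k,\\ \chi(u-c)\,\tau_{k+1,j}(c)&\text{if }t_j>k.\end{cases}
\end{equation}
This is checked in polynomial time by running each of the first $k+1$ machines for $k$ steps. From now on, $\Omega$ denotes the SFT given by Proposition \ref{prop:sim} for this rule and a large $K$.

\begin{prop}\label{prop:tail}
Let $\phi$ be a finitary map from an i.i.d.\ $\Z^2$-process $X$ into $\Omega$. If $j<t_j<\infty$, then
\[
\PP[R_\phi>L_{t_j-1}]\ge(26L_j)^{-2}.
\]
\end{prop}

\begin{proof}
Write $t=t_j$ and $\ell=L_{t-1}$. In the hierarchy $\Psi(\phi(X))$, put $\gamma_0(z)=z$ and let $\gamma_{k+1}(z)$ be the parent of $\gamma_k(z)$. Then $|\gamma_k(z)-z|\le4L_k$. By (\ref{eq:tau}),
\[
G(z):=\chi(z-\gamma_j(z))\,\tau_{j,j}(\gamma_j(z))=\chi(z-\gamma_t(z)).
\]

Take $z=(14\ell+1,0)$. If $\gamma_t(0)=\gamma_t(z)$, then $G(0)G(z)=-1$. Both $\gamma_{t-1}(0)$ and $\gamma_{t-1}(z)$ lie in $B(0,19\ell)$. So if their parents differ, $V_t$ meets $B(0,2L_t+19\ell)\setminus B(0,2L_t-19\ell)$. By (\ref{eq:density}), this has probability $O(\ell/L_t)=O(2^{-K})$, which is at most $\frac14$ for large $K$. Hence $\EE[G(0)G(z)]\le-\frac12$.

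On the other hand, the first expression for $G$ and Proposition \ref{prop:sim}(i) show that $G(v)$ is determined by $\phi(X)$ on $B(v,6L_j)$. Put $\tilde G(v)=G(v)$ if all sites of this square have coding radius at most $\ell$, and $\tilde G(v)=0$ otherwise. Then $\tilde G(v)$ is a function of $X$ on $B(v,7\ell)$. So $\tilde G(0)$ and $\tilde G(z)$ are independent and identically distributed, and their product has nonnegative mean. Therefore
\[
\EE[G(0)G(z)]\ge-2(13L_j)^2\,\PP[R_\phi>\ell].
\]
Comparing the two bounds gives the claim.
\end{proof}

\noindent\textbf{Theorem \ref{thm:slow}.} \textit{For every $d\ge2$ there is a $\Z^d$-SFT that carries a finitary factor of an i.i.d.\ process, but such that for no such factor map $\phi$ is $\PP[R_\phi>r]$ bounded by a computable sequence of rationals tending to zero. In particular, $\EE[R_\phi^\alpha]=\infty$ for all such $\phi$ and all $\alpha>0$.}

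\begin{proof}
Let $d=2$. Give each site an infinite sequence of independent uniform variables. For $k\ge1$, let $V_k$ be the greedy maximal $L_k$-separated subset of $\Z^2$, with the $k$th variables as priorities. A given path with $m$ vertices is increasing with probability $1/m!$. So a.s.\ only finitely many sites can be reached from a given site by increasing paths, and membership in $V_k$ is decided in a finite window.

Put $\tau_{k,j}=0$ if $t_j=\infty$. If $t_j<\infty$, then (\ref{eq:tau}) determines $\tau_{k,j}$ locally from finitely many nets. We obtain a stationary random hierarchy, each finite piece of which is decided in a finite window. It lies a.s.\ in $\HH_0$, where $\Psi^{-1}$ is continuous. Its image under $\Psi^{-1}$ is thus a finitary factor with values in $\Omega$.

Now suppose that some finitary $\phi$ into $\Omega$ satisfies $\PP[R_\phi>r]\le\varepsilon_r$, with $\varepsilon_r\to0$ computable. Given $j$, compute an $r$ with $\varepsilon_r<(26L_j)^{-2}$. If $j<t_j<\infty$, Proposition \ref{prop:tail} gives $t_j\le L_{t_j-1}<r$. So the $j$th machine halts if and only if it halts within $\max(j,r)$ steps. This would decide the halting problem, which is impossible. A finite moment would give such a computable bound by Markov's inequality, so all moments are infinite.

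For $d>2$, require every plane $\Z^2\times\{y\}$ to lie in $\Omega$. Coding the planes independently gives a finitary factor. Conversely, a finitary map from $A^{\Z^d}$ restricts on one plane to a finitary map from the i.i.d.\ $\Z^2$-process with alphabet $A^{\Z^{d-2}}$, and the coding radius does not increase.
\end{proof}

\begin{thebibliography}{99}
\bibitem{vdBS} J. van den Berg and J. E. Steif, On the existence and nonexistence of finitary codings for a class of random fields, \emph{Ann. Probab.} 27 (1999), 1501--1522.
\bibitem{BBLW} K. Berlow, A. Bernshteyn, C. Lyons and F. Weilacher, Separating complexity classes of LCL problems on grids, arXiv:2501.17445.
\bibitem{Boyle} M. Boyle, Open problems in symbolic dynamics, \emph{Contemp. Math.} 469 (2008), 69--118.
\bibitem{CGT} J.-R. Chazottes, S. Gallo and D. Y. Takahashi, Finitary coding and Gaussian concentration for random fields, arXiv:2602.14618.
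\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.
\bibitem{Gabor} U. Gabor, Moments of finitary factor maps between Bernoulli processes, arXiv:2509.06018.
\bibitem{Gacs} P. G\'acs, Reliable cellular automata with self-organization, \emph{J. Stat. Phys.} 103 (2001), 45--267.
\bibitem{GJKS} S. Gao, S. Jackson, E. Krohne and B. Seward, Forcing constructions and countable Borel equivalence relations, \emph{J. Symb. Log.} 87 (2022).
\bibitem{GR} J. Greb\'{\i}k and V. Rozho\v{n}, Local problems on grids from the perspective of distributed algorithms, finitary factors, and descriptive combinatorics, arXiv:2103.08394.
\bibitem{HSW} A. E. Holroyd, O. Schramm and D. B. Wilson, Finitary coloring, \emph{Ann. Probab.} 45 (2017), 2867--2898.
\bibitem{KS} M. Keane and M. Smorodinsky, Finitary isomorphisms of irreducible Markov shifts, \emph{Israel J. Math.} 34 (1979), 281--286.
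\bibitem{MS} K. Marton and P. C. Shields, The positive-divergence and blowing-up properties, \emph{Israel J. Math.} 86 (1994), 331--348.
\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989, 148--188.
\bibitem{Mis} M. Misiurewicz, A short proof of the variational principle for a $\Z_+^N$ action on a compact space, \emph{Ast\'erisque} 40 (1976), 147--157.
\bibitem{RS} G. Ray and Y. Spinka, Proper $3$-colorings of $\Z^2$ are Bernoulli, arXiv:2004.00028.
\bibitem{Spinka} Y. Spinka, Finitary codings for spatial mixing Markov random fields, arXiv:1803.10578.
\bibitem{Steif} J. E. Steif, An elementary proof of Marton and Shields' obstruction to finitary coding, arXiv:2608.15179.
\end{thebibliography}

\end{document}
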